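\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\hs}{\hat s}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varpi}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sM}{\mathsf M}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\st}{\mathsf t}
\newcommand{\sx}{\mathsf x}
\newcommand{\bC}{\bar C}

\title{\scshape Black hole formation from small vacuum perturbations\\ of five-dimensional anti-de Sitter space}
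\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the vacuum Einstein equations with negative cosmological constant in $4+1$ dimensions, with reflecting boundary conditions. We construct smooth perturbations of anti-de Sitter space, of arbitrarily small size $\e$ in the scale-invariant Sobolev norm, which form a trapped surface after $O(\e^{-2})$ reflections. Within the biaxial Bianchi IX class in which we work, anti-de Sitter space is Cauchy stable in this norm. This proves the AdS instability conjecture of Dafermos and Holzegel for the five-dimensional vacuum equations, in the critical topology. Every global solution in the class whose light cones do not degenerate is unstable in the same sense.

The quadratic self-interaction of a gravitational pulse makes the speed of light depend on position, and this pushes any much shorter pulse to higher frequencies. We iterate the effect over many scales. The total blue-shift then obeys a Riccati inequality and diverges while the initial data remain small.
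\end{abstract}

\tableofcontents

\section{Introduction}

Small waves in an unbounded medium usually disperse before their interactions matter. Under confinement they meet again and again, and a weak nonlinearity may carry energy to very short scales. In general relativity the outcome can be drastic, because sufficiently concentrated energy creates a black hole.

The basic confining solution of the Einstein equations is anti-de Sitter space (AdS), whose conformal boundary reflects waves back to the interior. In 2006 Dafermos and Holzegel \cite{DH} conjectured that arbitrarily small perturbations of AdS, evolving by the vacuum equations with reflecting boundary conditions, can form black holes. Bizo\'n and Rostworowski observed collapse numerically on the time scale $\e^{-2}$, first for a scalar field \cite{BR1} and then for the five-dimensional vacuum equations \cite{BR2}. Moschidis \cite{Mo1,Mo2} proved the analogous statement for two matter models. The vacuum conjecture itself is listed as open in \cite[\S1.4.1]{KM}. We prove it in dimension $4+1$.

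\smallskip
We solve ${\rm Ric}(g)=-4g$ in the biaxial Bianchi IX class of \cite{BCS}:
\begin{equation}\label{metric}
g=\frac{-AN^2dt^2+A^{-1}dx^2+\sin^2x\;h_B}{\cos^2x},\qquad h_B:=\tfrac14\big(e^{2B}(\sigma_1^2+\sigma_2^2)+e^{-4B}\sigma_3^2\big).
\end{equation}
Here $x\in[0,\frac\pi2)$, the $\sigma_i$ are the standard left-invariant forms on $S^3$, and $A,N,B$ depend on $(t,x)$. Put
\[
c:=AN,\qquad Q:=B_x,\qquad W(B):=1-\tfrac13(4e^{-2B}-e^{-8B})=8B^2+O(B^3),\qquad W\ge0 .
\]
The function $c$ is the radial speed of light. The Einstein equations reduce to \cite[(4)--(7)]{BR2} (with the sign of $B$ in \eqref{metric} as in \cite{Do}), that is,
\begin{equation}\label{EE}
\begin{aligned}
&B_t=cP, &&P_t=\frac{(\tan^3x\;cQ)_x}{\tan^3x}-\frac{NW_B}{2\sin^2x},\\
&N_x=\sin 2x\,(Q^2+P^2)N,\qquad &&c_x=(4\tan x+2\cot x)(N-c)-2\cot x\;NW ,
\end{aligned}
\end{equation}
together with a constraint that follows from these (Section \ref{sec:setting}). We require $A(t,0)=1$, $N(t,\frac\pi2)=1$ and
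\begin{equation}\label{phipsi}
B=s\hs^2\phi,\qquad P=s\hs^2\psi,\qquad s:=\sin^2x,\quad \hs:=1-s .
\end{equation}
A \emph{smooth solution} on a time interval $I$ is a solution with $u:=(\phi,\psi)$ smooth in $(t,s)\in I\times[0,1]$ and with $c>0$. Its metric is smooth on $I\times\R^4$, and $\cos^2x\,g$ extends smoothly to infinity, where it induces $-dt^2+g_{S^3}$. This is the reflecting (Dirichlet) condition. Since $A>0$, no symmetry orbit is trapped. AdS is the solution $u=0$.

We measure data in the norm
\[
\|(B,P)\|_{\rm crit}^2:=\int_0^{\pi/2}\Big(B_{xx}^2+P_x^2+\frac{B_x^2+P^2}{\sin^22x}+\frac{B^2}{\sin^42x}\Big)\tan^3x\,dx .
\]
Near the centre this is the $H^2\times H^1$ norm of the metric perturbation, which is scale invariant in four space dimensions.

\begin{theorem}\label{thm:intro}
There are $\e_0,C>0$ such that the following holds for $0<\e\le\e_0$.
\begin{itemize}
\item[(i)] All smooth data with $\|(B,P)\|_{\rm crit}\le\e$ launch a smooth solution on $[0,(C\e)^{-1}]$, whose norm stays below $C\e$.
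\item[(ii)] Some smooth data with $\|(B,P)\|_{\rm crit}\le\e$ launch a smooth solution on an interval $[0,T]$, $T\le C\e^{-2}$, such that the future Cauchy development of the slice $\{t=T\}$ contains a closed trapped surface.
\end{itemize}
\end{theorem}

By the Raychaudhuri equation, the area radius decreases along both null hypersurfaces leaving the trapped surface. Neither reaches infinity, so the surface lies in a black hole region. The conjecture does not prescribe a norm. The minimal requirement formulated in \cite{Mo2} is that AdS be Cauchy stable in it, and this is statement (i).

The closest earlier work is \cite{Mo2}, on the spherically symmetric Einstein--massless Vlasov system. There, smooth data that are small in a scale-invariant norm consist of many beams of rapidly decreasing widths, and the later beams gain energy from the earlier ones. The use of such a hierarchy, and its nonlinear gain, are due to Moschidis. In vacuum the beams must be replaced by waves, which focus at the centre, leave tails and overlap. Single bounces of a scalar shell were analysed formally in \cite{DFLY}, where it was noticed that reversing the profile reverses the sign of the effect. Kehle and Moschidis \cite{KM} proved growth of Sobolev norms for a quasilinear model equation on Schwarzschild--AdS.

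Our mechanism comes from the work of Langella, Maspero, Murgante and Terracina \cite{LMMT} on water waves. They show that quadratic interactions of low modes generate a transport operator whose velocity, of size $\e^2$, depends on position. Where this velocity field compresses, it drives a much smaller high-frequency wave to higher frequencies. In our problem the velocity is the correction to $c$. We reuse each amplified wave as the source of the next velocity field. A similar accumulation over scales occurs for the Euler equations in critical spaces \cite{BL,EJ}. The last step, in which a large blue-shift turns a small pulse into a trapped surface, follows the ideas of Christodoulou \cite{Ch1,Ch2}; see also \cite{AL}.

\subsection{Main theorem}

Let a prime denote $\partial_s$, and set
\[
\vp:=s\hs,\qquad \vr_j:=s^{3+j}\hs^{2+j},\qquad \|f\|_{(j)}^2:=\int_0^1f^2\vr_j\,ds,\qquad \|f\|^2_{H^k}:=\sum_{j\le k}\|f^{(j)}\|_{(j)}^2 .
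\]
We write $\|u\|_k$ for the norm of $\cH^k:=H^k\times H^{k-1}$, where $H^{-1}$ is the dual of $H^1$. Thus $\|u\|_1$ is the energy norm, and $\|u\|_2$ is equivalent to $\|(B,P)\|_{\rm crit}$ by Hardy's inequality \eqref{hardy}.

\begin{theorem}\label{thm:main}
Let $u^\flat$ be a smooth solution on $[0,\infty)$ with $c\ge c_0>0$. For all $\e,\mu\in(0,1)$ there are $T\le C(c_0)\e^{-2}$ and a smooth solution $u$ on $[0,T]$ such that
\[
\|u(0)-u^\flat(0)\|_2\le\e,\qquad \sup_{0\le t\le T}\|u(t)-u^\flat(t)\|_1\le\mu,
\]
and the future Cauchy development of $\{t=T\}$ contains a closed trapped surface.
\end{theorem}

We add three remarks.

\smallskip\noindent{\sc 1. \underline{Time scale:}} The bound $\e^{-2}$ is the one observed in \cite{BR2}. We do not prove that it is optimal. Our lower bound is $\e^{-1}$.

\smallskip\noindent{\sc 2. \underline{Other backgrounds:}} No smallness of $u^\flat$ is assumed. The theorem applies to any smooth time-periodic solution, such as those computed numerically in \cite{Ma}. None of these is surrounded by an island of stability in the critical topology.

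\smallskip\noindent{\sc 3. \underline{What is not proved:}} Our data are smooth, but we claim no smallness in $\cH^k$ for $k>2$. Collapse from data that are small in those stronger norms, and the vacuum conjecture in dimension $3+1$, are not settled here.

\begin{proof}[\bf Proof of Theorem \ref{thm:intro}]
Statement (ii) is Theorem \ref{thm:main} with $u^\flat=0$. Statement (i) is proved in Appendix \ref{app:cauchy}.
\end{proof}

\subsection{Scheme of the proof and structure of the paper}

We follow one radial light ray through $M$ passages at the centre. Let $e^{b_n}$ be its blue-shift at the $n$-th passage, and let $\Sigma_n:=\sum_{i\le n}e^{3b_i}$.

\smallskip\noindent{\bf 1. Critical estimates.} Sections \ref{sec:setting} and \ref{sec:apriori} show that one scale-invariant spacetime integral controls the solution.

\smallskip\noindent{\bf 2. Thin perturbations.} In Section \ref{sec:pert} we add to a solution a pulse of critical size $a$ and width $w\to0$. The pulse evolves almost linearly. The admissible size of $a$ depends on critical norms of the background only, and this allows iteration.

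\smallskip\noindent{\bf 3. Focusing pulses.} In Section \ref{sec:pulse} we choose a pulse that travels along the ray and compresses nearby rays. Its critical size at the $n$-th passage is $ae^{3b_n/2}$.

\smallskip\noindent{\bf 4. Riccati inequality.} In Section \ref{sec:growth} we show that the pulse increases $b_n$ by at least a constant times $a^2\Sigma_n$. Hence $\Sigma_M$ increases by a constant times $a^2\Sigma_M^2$. Initially $\Sigma_M\gtrsim M$, so the blue-shift diverges while $\sum a^2\lesssim1/M$.

\smallskip\noindent{\bf 5. Collapse.} In Section \ref{sec:trapped} one more small pulse is amplified until it forms a trapped surface.

\section{Basic properties of the equations and functional setting}\label{sec:setting}

\noindent{\bf The equations in the variable $s$.} Define
\[
q:=\vp\phi'+(1-3s)\phi,\qquad \fe:=4q^2+\vp\psi^2,\qquad \cD:=\vr_{-1}\fe+\hs^{-2}W(B),
\]
so that $B'=\hs q$ and $Q^2+P^2=s\hs^3\fe$. The second line of \eqref{EE} gives
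\begin{equation}\label{coeff}
\log N=-\int_s^1s\hs^3\fe,\qquad G:=\frac{N-c}{\vp}=\frac{\hs}{s^2}\int_0^sN\cD,\qquad c'=(1+s)G-\frac{NW}s .
\end{equation}
Hence $N$ is nondecreasing in $s$, $c\le N\le1$, and $c=1$ at $s=1$. The operators
\[
L_jf:=-4\vr_j^{-1}(\vr_{j+1}f')'+(6+2j)^2f
\]
satisfy $(L_jf)'=L_{j+1}f'$. The first line of \eqref{EE} becomes
\begin{gather}
\partial_tu=\cA_uu,\qquad \cA_u:=\cA[c,\cV],\qquad \cA[c,\cV](\phi,\psi):=\big(c\psi,\;-cL_0\phi+4\vp c'\phi'+\cV\phi\big),\label{sys}\\
\cV:=4(1-3s)c'-8\hs G-\hs^2NW_2(B)\phi,\qquad W_2(B):=\frac{W_B-16B}{2B^2}.\notag
\end{gather}
The function $W_2$ is entire. Let $m:=(1-A)s/\hs^2$ be the mass function. The remaining Einstein equation is $m_t=4\tan^3x\,AcQP$. Differentiating $m_x=2\tan^3x\,(A(Q^2+P^2)+W/s)$ in $t$ and using \eqref{EE}, one finds that $N(m_t-4\tan^3x\,AcQP)$ does not depend on $x$. It vanishes at $x=0$, so this equation holds too.

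\smallskip\noindent{\bf Local existence.} Identify functions of $s$ with $O(8)\times O(6)$-invariant functions on $S^{13}\subset\R^8\times\R^6$, where $s$ is the squared length of the first component. Then $L_0=36-\Delta$, the space $H^k$ is the usual Sobolev space, and
\[
\cA[c,\cV](\phi,\psi)=\big(c\psi,\ {\rm div}(c\nabla\phi)+(\cV-36c)\phi\big).
\]
For smooth $c>0$ and $\cV$, the propagator of this operator is therefore bounded on every $\cH^k$, $k\ge0$. Taking a primitive in $s$ maps $H^{k-1}$ to $H^k$. The average $\hat J(s):=\int_0^1\tau^2J(\tau s)d\tau$ is bounded on $H^k$, by Minkowski's inequality. So \eqref{coeff} shows that for $k\ge8$ the map $u\mapsto(c,\cV)$ from $\cH^k$ to $H^k\times H^{k-1}$ is tame, and Lipschitz on bounded sets. The standard iteration for quasilinear wave equations \cite[Ch.~16]{Ta} now applies: smooth data with $c>0$ have a unique smooth solution, which continues as long as $\|u\|_9$ and $1/\min c$ stay bounded.

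\smallskip\noindent{\bf Weighted quantities.} We use throughout Hardy's inequality
\begin{equation}\label{hardy}
\int_0^1f^2s^\alpha\hs^\beta\lesssim\int_0^1(f'^2+f^2)s^{\alpha+2}\hs^{\beta+2},\qquad\alpha,\beta>-1 .
\end{equation}
Put $|u|_l^2:=|\phi^{(l)}|^2+|(\vp\phi')^{(l)}|^2+\vp|\psi^{(l)}|^2$. Then $\|u\|_k^2\simeq\sum_{l<k}\int|u|_l^2\vr_{l-1}$ for $k\ge1$. Set
\[
E_u(s):=\int_0^s|u|_0^2\vr_{-1},\quad Y(u):=\int_0^1|u|_0^2s\hs,\quad Z(u):=\int_0^1|u|_0^2s^{1/2}\hs,\quad Z_N(u):=\int_0^1N|u|_0^2s^{1/2}\hs .
\]
The fundamental theorem of calculus and \eqref{hardy} give
\begin{gather}
sB^2\lesssim E_u(s)\lesssim\min\{\|u\|_1^2,\ sY,\ s^{3/2}Z\},\qquad Y^{1/2}+\sup\vp|u|_0\lesssim\|u\|_2,\label{P1}\\
s^{3/2}\hs^2\phi^2\lesssim\int_s^1|u|_0^2s^{1/2}\hs\le Z .\label{P2}
\end{gather}
By \eqref{coeff}, \eqref{P2} and the monotonicity of $N$, with a constant depending on $\sup|B|$,
\begin{equation}\label{P3}
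\sqrt s\,(G+NW/s)+|c_x|\lesssim Z_N\le Z .
\end{equation}

\section{A priori estimates}\label{sec:apriori}

For $f=(\phi,\psi)$ defined on a time interval $I$, let $\sM_k(f)^2:=\sum_{l<k}\|s^{-3/4}\phi^{(l)}\|_{(l)}^2$ and
\[
\|f\|_{S^k}^2:=\sup_I\|f\|_k^2+\int_I\sM_k(f)^2dt+\sup_{0<\lambda\le1}\int_I\!\int_0^1\frac{\lambda}{(\sqrt s+\lambda)^2}\sum_{l<k}|f|_l^2\vr_{l-1}\,ds\,dt .
\]
For $0<\lambda\le\frac12$ we have
\begin{align}
\sup_I\|f\|_2^2+\int_IZ(f)&\lesssim\lambda^{-2}\|f\|_{S^1}^2+\lambda^2\|f\|_{S^3}^2,\label{int1}\\
\int_IY(f)&\lesssim\lambda^{-1}\|f\|_{S^1}^2+\lambda\int_IZ(f).\label{int2}
\end{align}
Indeed, the bound on $\|f\|_2$ is ordinary interpolation, and the parts of the integrals with $s\ge\lambda^2/2$ are bounded directly by the $S^1$ terms. For $s\le\lambda^2$, \eqref{int2} is immediate. For \eqref{int1} one uses there the rescaled Hardy inequality $\int_0^{\lambda^2}s^{1/2}|f|_0^2\lesssim\int_0^{\lambda^2}s^{9/2}|f|_2^2+\int_{\lambda^2/2}^{\lambda^2}s^{1/2}|f|_0^2$.

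\begin{definition}[\bf $R$-bounded solutions]
A smooth solution is $R$-bounded on $I$ if $\sup_I\|u\|_2\le R$ and
\begin{equation}\label{bdd}
|I|\le R,\qquad c\ge1/R,\qquad|B|\le R,\qquad\int_IZ(u)\,dt\le R .
\end{equation}
\end{definition}

Constants $C_R$ depend on $R$ only. Constants $\bC$ may depend on all derivatives of a fixed background.

\begin{proposition}[\bf Critical estimates]\label{prop:ap}
Let $u$ be a smooth solution satisfying \eqref{bdd}, and let $t_0\in I$.
\begin{itemize}
\item[(i)] For every smooth $f$, $\ \|f\|_{S^1}\le C_R\big(\|f(t_0)\|_1+\int_I\|\partial_tf-\cA_uf\|_1\big)$.
\item[(ii)] $\|u\|_{S^2}\le C_R\|u(t_0)\|_2$.
\item[(iii)] If $u$ is $R$-bounded, then $\|u\|_{S^3}\le C_R\|u(t_0)\|_3$, and $u$ extends smoothly beyond the closure of $I$.
\item[(iv)] If $I$ is compact and $\partial_tp=\cA[c,\tilde\cV]p$ with $\tilde\cV$ smooth, then $\|p\|_{S^k}\le C_R\|p(t_0)\|_k+\bC\sup_I\|p\|_{k-1}$ for $k=1,2,3$.
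\end{itemize}
\end{proposition}

The proof combines a linear estimate with a tame estimate.

\begin{lemma}[\bf Energy and Morawetz estimates]\label{lem:lin}
Let $1/R\le c\le1$, and let $f=(\phi,\psi)$ be smooth with
\[
\partial_t\phi^{(j)}=c\psi^{(j)}+F_j,\qquad\partial_t\psi^{(j)}=-cL_j\phi^{(j)}+\tilde F_j,\qquad j<k .
\]
Put $\mathcal F:=\sum_{j<k}(\|F_j\|_{(j)}+\|F_j'\|_{(j+1)}+\|\tilde F_j\|_{(j)})$. There is a quadratic form $\mathcal E_k(f)\simeq\|f\|_k^2$, independent of $c$, such that
\begin{equation}\label{energy}
\Big|\frac d{dt}\mathcal E_k\Big|\lesssim\|c_x\|_\infty\mathcal E_k+\mathcal E_k^{1/2}\mathcal F .
\end{equation}
Moreover $\|f\|_{S^k}\le C_{R,k}\big(\|f(t_0)\|_k+\int_I((1+\|c_x\|_\infty)\|f\|_k+\mathcal F)\big)$.
\end{lemma}

\begin{proof}
Let $\vartheta_j:=\sin^{j+7/2}x\,\cos^{j+5/2}x$. Then
\[
\vartheta_jL_j\vartheta_j^{-1}=-\partial_x^2+V_j,\qquad V_j:=\frac{(j+3)^2-\frac14}{\sin^2x}+\frac{(j+2)^2-\frac14}{\cos^2x}.
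\]
The pair $(\Phi,\Psi):=\vartheta_j(\phi^{(j)},\psi^{(j)})$ solves $\Phi_t=c\Psi+\vartheta_jF_j$, $\Psi_t=c(\Phi_{xx}-V_j\Phi)+\vartheta_j\tilde F_j$. It vanishes at least to order $5/2$ at both ends, so no boundary terms arise below. Let $\mathcal E_k$ be the sum over $j<k$ of $\int(\Psi^2+\Phi_x^2+V_j\Phi^2)dx$. One integration by parts gives \eqref{energy}. For $\zeta:=x\cos x/(x+\lambda)$ we find in the same way
\[
-\frac d{dt}\int\zeta\Psi\Phi_x\,dx=\frac12\int c\big(\zeta_x(\Psi^2+\Phi_x^2)-(\zeta V_j)_x\Phi^2\big)dx+O\big(\|c_x\|_\infty\mathcal E_k+\mathcal E_k^{1/2}\mathcal F\big).
\]
Uniformly in $\lambda$, we have $\zeta_x\ge\lambda(x+\lambda)^{-2}-C$ and $-(\zeta V_j)_x\ge x^{-2}(x+\lambda)^{-1}-CV_j$. Integration in time bounds the last term of the $S^k$ norm. The limit $\lambda\to0$ bounds $\int\sM_k^2$.
\end{proof}

Differentiate \eqref{sys} $j$ times in $s$, and note that $|(L_0\phi)^{(l)}|\lesssim\sum_{i\le l+1}|u|_i$. By Leibniz' rule, $u$ satisfies the equations of Lemma \ref{lem:lin} with
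\begin{equation}\label{Nk}
\mathcal F\lesssim\cN_k:=\sum_{j<k}\Big(\sum_{h\in\{G,\,NW/s\}}\ \sum_{i+l\le j}\big\|h^{(i)}|u|_l\big\|_{(j)}+\big\|(\hs^2NW_2(B)\phi^2)^{(j)}\big\|_{(j)}\Big).
\end{equation}
The next lemma is proved in Appendix \ref{app:tame}.

\begin{lemma}[\bf Tame estimates]\label{lem:tame}
For $k\le3$ one has $\cN_k\lesssim Z\|u\|_k+Z^{1/2}\sM_k(u)$. The constant depends only on $\sup|B|$ if $k\le2$, and only on $\|u\|_2$ if $k=3$. For $k\ge4$ one has $\cN_k\lesssim1+\|u\|_k$, with a constant depending on $k$ and $\|u\|_3$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:ap}]
Split $I$ into at most $C_R$ intervals on which $\int(1+Z)$ is small. On each of them, by \eqref{P3} and Cauchy--Schwarz, the time integral of $(1+\|c_x\|_\infty+Z)\|f\|_k+Z^{1/2}\sM_k(f)$ is absorbed by the left side in Lemma \ref{lem:lin}. With Lemma \ref{lem:tame}, this proves (ii) and the estimate in (iii). It also proves (i), since \eqref{P2} and \eqref{P3} give $\|4\vp c'\phi'+\cV\phi\|_{(0)}\le C_R(Z\|f\|_1+Z^{1/2}\sM_1(f))$ for $f=(\phi,\psi)$. For $k\ge4$, \eqref{energy} and Lemma \ref{lem:tame} bound $\|u\|_k$ on $I$, so $u$ extends. In (iv), the source terms in which $c'$ appears undifferentiated are at most $C_RZ\|p\|_k$, and all others are at most $\bC\|p\|_{k-1}$.
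\end{proof}

In the iteration we shall keep track of the weighted integral $\cZ(u;T):=\int_0^TZ_N(u)\,dt$.

\begin{lemma}\label{lem:control}
Let $u$ be a smooth solution on $[0,T]$, and suppose that $T$, $\|u(0)\|_2$, $|B|$, $1/A$ and $\cZ(u;T)$ are at most $R$. Then $u$ is $C_R$-bounded.
\end{lemma}

\begin{proof}
Let $\Gamma(t):=-\log N(t,0)=\int\sin2x\,(Q^2+P^2)dx$. By \eqref{EE},
\[
\dot\Gamma=2\int\big((6-2\cos2x)cQP+\sin2x\;c_xQP-\cot x\;NPW_B\big)dx .
\]
Hence $|\dot\Gamma|\le C_RZ_N(1+\Gamma)$. Also $\Gamma(0)\lesssim R^2$, so $N\ge1/C_R$. This gives \eqref{bdd} with $C_R$ in place of $R$, and Proposition \ref{prop:ap}(ii) bounds $\|u\|_2$.
\end{proof}

\section{High-frequency perturbations}\label{sec:pert}

We now compare a thin nonlinear perturbation with a linear wave. Bars denote quantities of the background $\bar u$, and $\delta c:=c-\bar c$, $\delta N:=N-\bar N$, and so on. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $w\to0$ with $\bar u$ and $a$ fixed.

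\begin{proposition}[\bf Thin perturbations]\label{prop:pert}
For every $R$ there is $a_R>0$ with the following property. Let $\bar u$ be $R$-bounded on a compact interval $I$ with endpoint $t_0$. Let $\tilde\cV$ be smooth, and let $p=p_w$ be smooth solutions of
\begin{equation}\label{peq}
\partial_tp=\cA[\bar c,\tilde\cV]p,\qquad\|p(t_0)\|_k\le w^{2-k}\quad(k=0,1,2,3).
\end{equation}
If $0<a\le a_R$ and $w$ is small enough, the solution $u$ with data $\bar u(t_0)+ap(t_0)$ exists on $I$. Moreover $v:=u-\bar u$ satisfies
\begin{gather}
\|v\|_{S^1}\le C_Raw,\qquad\sup_I\|v\|_2^2+\int_IZ(v)\le C_Ra^2,\qquad\int_IY(v)\le C_Ra^2w,\label{pert1}\\
\int_IZ(v-ap)\le C_Ra^3,\qquad\int_I\|\delta c\|_\infty\le C_Ra^2w .\label{pert2}
\end{gather}
\end{proposition}

Only the threshold for $w$ depends on higher norms of $\bar u$. This is possible because the terms that carry such norms act compactly on $v$, as the next lemma shows. For $v=(\delta\phi,\delta\psi)$ define the quadratic form
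\[
\cQ[v]:=\sin2x\,\Big(\frac{(1+s)\hs}{s^2}\int_0^s\bar N\big(\vr_{-1}\fe(v)+8\hs^{-2}\delta B^2\big)-\frac{8\bar N\delta B^2}s\Big).
\]
By \eqref{P1} and polarization,
\begin{equation}\label{Qbd}
\|\cQ[v]-\cQ[f]\|_\infty\lesssim Z(v-f)^{1/2}Z(v+f)^{1/2}.
\end{equation}

\begin{lemma}[\bf Differences]\label{lem:diff}
There is a seminorm $\ell$ on $\cH^1$, depending on $\bar u$, such that
\begin{equation}\label{ehr}
\ell(v)\le\eta\|v\|_1+\bC_\eta\|v\|_0\qquad\text{for every }\eta>0,
\end{equation}
and such that the following holds. Let $t\in I$ and $u=\bar u(t)+v$, with $v$ smooth and $\|v\|_2\le1$. Write $\nu=\|v\|_1$, $Y=Y(v)$, $\ell=\ell(v)$ and $\delta\cA=\cA_u-\cA_{\bar u}$. Then
\begin{gather}
N\le e^\ell\bar N,\qquad|\delta N|+|\delta c|\le C_R\min\{Y,\nu^2/s\}+\bC(\ell+\nu^2),\label{D1}\\
\|\delta\cA f\|_1\le\big(C_RY+\bC(\ell+\nu^2)\big)\|f\|_2+C_RZ(v)^{1/2}\sM_1(f),\label{D2}\\
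\|\delta\cA\bar u\|_1\le\bC(\ell+\nu Y^{1/2}),\qquad\|\delta\cA v\|_0\le\bC\nu Y^{1/2},\label{D3}\\
\|\delta c_x-\cQ[v]\|_\infty\le C_R(\|\delta N\|_\infty+\|\delta B\|_\infty)Z(v)+\bC(\nu+Y).\label{D4}
\end{gather}
\end{lemma}

\begin{proof}
Let $\fe_1$ and $\cD_1$ be the parts of $\delta\fe$ and $\delta\cD$ linear in $v$, and let $\cD_2:=\delta\cD-\cD_1$. Then
\[
|\fe_1|\le\bC|v|_0,\qquad\bar\cD\le\bC\vr_{-1},\qquad|\cD_1|\le\bC\vr_{-1}|v|_0,\qquad|\cD_2|\le C_R\vr_{-1}|v|_0^2 .
\]
Define
\[
\ell(v):=\|\delta\phi\|_{(0)}+\sup_{t\in I,\,s}\Big(\Big|\int_s^1s\hs^3\fe_1\Big|+s^{-5/4}\Big|\int_0^s\bar N\cD_1\Big|+s^{3/4}|\delta B|\Big).
\]
For $\nu\le1$, the three functions under the supremum are bounded and equicontinuous in $(t,s)$. This follows from Cauchy--Schwarz and \eqref{P1}; in particular the last two are $O(s^{1/4})$. By the theorems of Arzel\`a--Ascoli and Rellich, $\ell$ is a compact seminorm, and \eqref{ehr} is Ehrling's lemma.

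The claims on $N$ follow from $\delta\log N=-\int_s^1s\hs^3(\fe_1+\fe(v))$ and $N,\bar N\le1$. Next,
\begin{equation}\label{split}
\delta(N\cD)=\bar N\cD_1+N\cD_2+\delta N(\bar\cD+\cD_1),\qquad\delta(NW)=\bar W\delta N+N\bar W_B\,\delta B+O_R(\delta B^2).
\end{equation}
Here $|\delta N(\bar\cD+\cD_1)|\le\vr_{-1}(\bC|\delta N|+|v|_0^2)$, $\bar W\le\bC s^2$ and $|\bar W_B|\le\bC s$. With \eqref{coeff} and \eqref{P1} we obtain
\begin{equation}\label{dc}
|\delta G|+|\delta c'|\le C_Rs^{-2}E_v(s)+\bC s^{-3/4}(\ell+\nu^2).
\end{equation}
Since $\delta c=0$ at $s=1$, integration gives \eqref{D1}. We also have
\[
|\delta\cV|\lesssim|\delta G|+|\delta c'|+\bC|\delta N|+C_R\hs^2|\delta\phi| .
\]
The first three terms are at most $s^{-1}(C_RY+\bC(\ell+\nu^2))$. Hardy's inequality absorbs the factor $s^{-1}$ into $\|f\|_2$, and \eqref{P2} handles the fourth term. This proves \eqref{D2}.

Since $E_v\lesssim\nu(sY)^{1/2}$ and $\nu^2\lesssim Y$, the same three terms are at most $\bC s^{-3/2}(\ell+\nu Y^{1/2})$. As $\|s^{-3/2}\|_{(0)}<\infty$, the first bound in \eqref{D3} follows. The divergence form of $\cA$ and Hardy's inequality give $\|\delta\cA v\|_0\lesssim(\|\delta c\|_\infty+\|s\,\delta\cV\|_\infty)\nu$, which yields the second.

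Finally, Taylor's formula gives $\delta W=\bar W_B\delta B+(8+O_R(|\bar B|+|\delta B|))\delta B^2$, and $|\bar B|\le\bC s$. So the terms of \eqref{split} that are quadratic in $v$ contribute $\cQ[v]$ to $\delta c_x=\sin2x\,\delta c'$, up to $C_R(\|\delta N\|_\infty+\|\delta B\|_\infty)Z(v)+\bC Y$. The terms containing $\cD_1$, $\bar\cD$, $\bar W$ or $\bar W_B$ contribute at most $\bC(\nu+\|\delta N\|_\infty)\le\bC(\nu+Y)$. This is \eqref{D4}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pert}]
Linear theory gives $\sup_I\|p\|_k=O(w^{2-k})$. Proposition \ref{prop:ap}(iv) and \eqref{int1} then give, for small $w$,
\begin{equation}\label{pbd}
\|p\|_{S^k}\le C_Rw^{2-k}\quad(k=1,2,3),\qquad\int_IZ(p)\le C_R .
\end{equation}
Put $z:=v-ap$. We assume, on a subinterval containing $t_0$, that
\begin{equation}\label{boot}
\|z\|_{S^1}\le aw,\qquad\sup\|z\|_2^2+\int Z(z)\le a^2,
\end{equation}
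and we improve these bounds. By \eqref{pbd} and \eqref{int2}, they imply \eqref{pert1}. By \eqref{D1}, $\|\delta c\|_\infty\le C_Ra^2+o(1)$, so $u$ is $C_R$-bounded. Proposition \ref{prop:ap}(iii) gives $\|u\|_{S^3}\le C_Ra/w$ for small $w$, and therefore
\begin{equation}\label{z3}
\|z\|_{S^3}\le C_Ra/w .
\end{equation}

\noindent{\sc Step 1: the compact terms are negligible.} We have $\partial_tv=\cA_{\bar u}v+\delta\cA\bar u+\delta\cA v$. Apply Duhamel's formula for $\cA_{\bar u}$, and write $v=v_1+v_2$, where $v_1$ is the contribution of $\delta\cA\bar u$. By \eqref{pert1}, $\int\nu Y^{1/2}=O(w^{3/2})$. Thus \eqref{D3} and $\|v(t_0)\|_0\le w^2$ give
\[
\|v_1(t)\|_1\le\bC\Big|\int_{t_0}^t\ell(v)\Big|+O(w^{3/2}),\qquad\|v_2(t)\|_0=O(w^{3/2}).
\]
In particular $v_1$, and hence $v_2$, is $O(w)$ in $\cH^1$. By \eqref{ehr}, $\ell(v_2)=o(w)$ uniformly in $t$. Gronwall's lemma gives $\sup\ell(v)=o(w)$. With \eqref{D1}, this proves the second bound in \eqref{pert2}.

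\smallskip\noindent{\sc Step 2: the error.} It vanishes at $t_0$ and solves
\[
\partial_tz-\cA_uz=\delta\cA\bar u+a\,\delta\cA p+a\big(0,(\bar\cV-\tilde\cV)\phi_p\big).
\]
In $L^1_t\cH^1$, the first term is $o(w)$ by \eqref{D3} and Step 1, and the third is $O(w^2)$. The second is at most $C_Ra^2w+o(w)$ by \eqref{D2}, \eqref{pert1} and \eqref{pbd}. So Proposition \ref{prop:ap}(i) gives $\|z\|_{S^1}\le C_Ra^2w$. Now \eqref{z3} and \eqref{int1} with $\lambda^2=aw^2$ give $\sup\|z\|_2^2+\int Z(z)\le C_Ra^3$. For small $a_R$ this improves \eqref{boot}. By continuity and Proposition \ref{prop:ap}(iii), the solution exists and obeys these bounds on all of $I$.
\end{proof}

\section{Focusing pulses}\label{sec:pulse}

\noindent{\bf Rays and blue-shift.} Through $s=\sin^2x$, we regard $c$ as a smooth, even, $\pi$-periodic function of $x\in\R$. A \emph{ray} is a solution of $\dot\gamma=c(t,\gamma)$ with $\gamma(0)=\gamma_0\in(0,\pi)$. It describes a radial light ray with its reflections unfolded. The $n$-th \emph{passage} at the centre occurs at the time $t_n$ with $\gamma(t_n)=n\pi$. Let
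\begin{equation}\label{bdef}
b(t):=-\int_0^tc_x(t',\gamma(t'))\,dt',\qquad b_n:=b(t_n),\qquad\Sigma_n:=\sum_{i=1}^ne^{3b_i}.
\end{equation}
Then $\partial\gamma(t)/\partial\gamma_0=e^{-b(t)}$. Equivalently $U_x(t,\gamma(t))=e^{b(t)}$, where $U_t+cU_x=0$ and $U(0,x)=x$. For an $R$-bounded solution, $|b|\le C_R$ by \eqref{P3}.

\smallskip\noindent{\bf The flat profile.} For complex-valued $F\in C_c^\infty(0,\infty)$, the function
\[
\beta(\st,\sx):={\rm Re}\int_0^\infty F(\omega)e^{-i\omega\st}\sqrt{\omega/2}\;\frac{J_3(\omega\sx)}{\sx}\,d\omega
\]
is a finite-energy solution of $\beta_{\st\st}=\beta_{\sx\sx}+3\beta_\sx/\sx-8\beta/\sx^2$. Put $\mathsf e:=\beta_\st^2+\beta_\sx^2+8\beta^2/\sx^2$. Plancherel's theorem in $\st$ shows that $\iint\mathsf e\,d\st\,d\sx<\infty$.

\begin{lemma}[\bf Concentration]\label{lem:conc}
Let $u$ be a smooth solution on $[0,T]$, and let $\gamma$ be a ray for which $T$ is not a passage time. After $F$ is multiplied by a small constant depending only on $F$, there is a family $p_w$ satisfying \eqref{peq} on the background $u$, with $t_0=0$, and having the following properties.
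\begin{itemize}
\item[(i)] Let $B_p:=s\hs^2\phi_p$. In the variables $(\st,\sx)=w^{-1}e^{b_n}\big(c(t_n,0)(t-t_n),\,x\big)$, one has $B_p/\sx^2\to e^{3b_n/2}\beta/\sx^2$ in $C^1_{\rm loc}(\R^2)$ as $w\to0$.
\item[(ii)] The part of $\int_0^TZ(p)\,dt$ coming from outside the sets $\{|t-t_n|+x\le\Lambda w\}$ tends to zero when first $w\to0$ and then $\Lambda\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $-\partial_y^2+V_0(y)$ on $(0,\frac\pi2)$ has eigenvalues $\omega_j^2$, where $\omega_j=6+2j$. Its normalized eigenfunctions are $e_j=C_j\vartheta_0(y)P_j^{(3,2)}(\cos2y)$, with $C_j\sim\sqrt{2\omega_j}$. Set
\[
\Phi_w(\tau,y):=w^{5/2}\,{\rm Re}\sum_jF(w\omega_j)e^{-i\omega_j\tau}e_j(y).
\]
This function is $\pi$-periodic in $\tau$. The Mehler--Heine formula \cite[Thm.~8.1.1]{Sz} states that $j^{-3}P_j^{(3,2)}(\cos(z/j))\to(z/2)^{-3}J_3(z)$, locally uniformly in $z\in\mathbb C$. Passing to the limit in the Riemann sum, we get
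\begin{equation}\label{MH}
w^{-3/2}\sx^{-7/2}\Phi_w(w\st,w\sx)\to\beta/\sx^2\qquad\text{in }C^\infty_{\rm loc}.
\end{equation}

We transplant $\Phi_w$ to the background by means of the conformal coordinates
\[
\tau:=\gamma_0-\tfrac12\big(U(t,x)+U(t,-x)\big),\qquad y:=\tfrac12\big(U(t,x)-U(t,-x)\big).
\]
They satisfy $\tau_t=cy_x$, $y_t=c\tau_x$ and $y_x>|\tau_x|$. About both $x=0$ and $x=\frac\pi2$, $\tau$ is even and $y-x$ is odd. Hence $\phi_p:=\Phi_w(\tau,y)/\vartheta_0(x)$ and $\psi_p:=\partial_t\phi_p/c$ are smooth in $(t,s)$. By conformal invariance of the two-dimensional wave operator, $\partial_tp=\cA[c,\tilde\cV]p$ with
\[
\tilde\cV=c\big(V_0(x)-(y_x^2-\tau_x^2)V_0(y)\big)+c_x\,\partial_x\log\vartheta_0 .
\]
This function is even about both ends, and its double poles cancel. It is therefore smooth in $(t,s)$. At $t=0$ we have $(\tau,y)=(\gamma_0,x)$, so $\|p(0)\|_k^2\simeq w^5\sum|F(w\omega_j)|^2\omega_j^{2k}$. This gives \eqref{peq} once $F$ is small. At $(t_n,0)$ we have $\tau=n\pi$, $\tau_x=0$ and $y_x=e^{b_n}$. So (i) follows from \eqref{MH}.

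For (ii), the region $x\ge\Lambda_1w$ contributes $O((\Lambda_1w)^{-2}\|p\|_{S^1}^2)=O(\Lambda_1^{-2})$, by \eqref{pbd}. In the region $x\le\Lambda_1w$, the integrand of $\int Z(p)\,dt$ is at most a constant times
\[
y^{-3}\big(|\partial_\tau\Phi_w|^2+|\partial_y\Phi_w|^2+y^{-2}\Phi_w^2\big)\,dy\,d\tau .
\]
Fix $\Lambda_2$, and integrate this density over $|\tau|\le\frac\pi2$, $y\le\Lambda_2w$. By Parseval's identity in $\tau$, the result is a Riemann sum. By Plancherel's theorem, its limit is the corresponding integral for $\sx^{3/2}\beta$ over $\R\times(0,\Lambda_2)$. By \eqref{MH}, the integrals over $|\tau|\le\Lambda w$ converge to their flat counterparts too. So the part with $\Lambda w\le|\tau|\le\frac\pi2$ vanishes in the double limit. Since $\tau(t,0)\in\pi\mathbb Z$ exactly at the passage times, letting $\Lambda_1\to\infty$ proves (ii).
\end{proof}

The flat analogue of $\cQ$ is the following function, which is odd in $\sx$:
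\[
\cQ_0(\st,\sx):=4\sx^{-3}\mathsf E-16\beta^2/\sx,\qquad\mathsf E(\st,\sx):=\int_0^\sx\sx^3\mathsf e .
\]
We have $\sup_\sx|\cQ_0|\lesssim\int\mathsf e\,d\sx$, which is integrable in $\st$. Put $I_\pm:=\int_0^\infty\cQ_0(\pm\sx,\sx)\,d\sx$. The number $I_-$ is the blue-shift gained by a ray on its way in, and $I_+$ is the amount lost on its way out.

\begin{lemma}[\bf Sign condition]\label{lem:sign}
One can choose $F$ so that $I_->I_+\ge0$.
\end{lemma}

\begin{proof}
Let $\beta_\pm(\sx):=\beta(\pm\sx,\sx)$. Since $\mathsf E_\st=2\sx^3\beta_\st\beta_\sx$, the derivative of $\mathsf E(\pm\sx,\sx)$ is $\sx^3(\partial_\sx\beta_\pm)^2+8\sx\beta_\pm^2$. Integrating by parts,
\[
I_\pm=2\int_0^\infty(\sx\,\partial_\sx\beta_\pm)^2\,\frac{d\sx}{\sx}\ \ge0 .
\]
Write $\omega^{5/2}F/\sqrt2=F_1+iF_2$ with $F_1,F_2$ real. Then $\sx\partial_\sx\beta_\pm=h_1\pm h_2$, where
\[
h_i(\sx)=\int F_i(\omega)k_i(\omega\sx)\frac{d\omega}\omega,\qquad k_1(z)+ik_2(z):=z\partial_z\big(e^{iz}J_3(z)/z\big).
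\]
Thus $I_+-I_-=8\int h_1h_2\,d\sx/\sx$. The kernels $k_i$ are $O(z^2)$ at $0$ and $O(z^{-1/2})$ at infinity. Their Mellin transforms are therefore analytic near the imaginary axis, and neither vanishes identically. So they are both nonzero on some interval of that axis. By Plancherel's theorem, the bilinear form $\int h_1h_2\,d\sx/\sx$ in $(F_1,F_2)$ is not zero. Changing the sign of $F_2$ if necessary, we get $I_->I_+$.
\end{proof}

We fix such an $F$, normalized as in Lemma \ref{lem:conc}, and set $\kappa:=\frac12(I_--I_+)>0$.

\section{Growth of the blue-shift}\label{sec:growth}

We first compute the effect of a single pulse, and then iterate.

\begin{proposition}[\bf One step]\label{prop:step}
There are an absolute constant $\kappa'$ and a nonincreasing function $R\mapsto a_R>0$ with the following property. Let $\bar u$ be $R$-bounded on $[0,T]$, and let $\bar\gamma$ be a ray for which $T$ is not a passage time. Take $p_w$ from Lemma \ref{lem:conc} and $0<a\le a_R$. Let $u$ be the solution of Proposition \ref{prop:pert}, and let $\gamma$ be its ray with $\gamma(0)=\bar\gamma(0)$. Then $\gamma\to\bar\gamma$ uniformly as $w\to0$, and for small $w$:
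\begin{itemize}
\item[(i)] $b_n\ge\bar b_n+\kappa a^2\bar\Sigma_n$ at every passage;
\item[(ii)] $\cZ(u;T')\le\cZ(\bar u;T')+\kappa'a^2(1+\bar\Sigma_n)$, for any fixed $T'\le T$ which is not a passage time and is preceded by exactly $n$ passages;
\item[(iii)] if $|\bar B|<R_0$ and $\bar A>1/R_0$ everywhere, for some $R_0\ge2$, then the same holds for $B$ and $A$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{pert2}, \eqref{P3} and Gronwall's lemma,
\begin{equation}\label{shift}
\sup|\gamma-\bar\gamma|+|t_n-\bar t_n|\le C_Ra^2w .
\end{equation}

(i) By \eqref{D1}, \eqref{P1} and \eqref{pert1}, $\|\delta N\|_\infty+\|\delta B\|_\infty\le C_Ra$. Then \eqref{D4}, \eqref{Qbd}, \eqref{pert1} and \eqref{pert2} give
\[
\int_0^T\|\delta c_x-a^2\cQ[p]\|_\infty\,dt\le C_Ra^{5/2}+o(1).
\]
Since $\bar c_x$ is smooth, \eqref{bdef} and \eqref{shift} imply
\begin{equation}\label{db}
\Big|b_n-\bar b_n+a^2\int_0^{t_n}\cQ[p](t,\gamma(t))\,dt\Big|\le C_Ra^{5/2}+o(1).
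\end{equation}
As $|\cQ[p]|\lesssim Z(p)$, Lemma \ref{lem:conc}(ii) reduces this integral to the windows $|t-\bar t_i|\le\Lambda w$. In the $i$-th window use the rescaled variables of Lemma \ref{lem:conc}(i), and recall that $\bar N=\bar c$ at the centre. The form $\cQ[p]\,dt$ converges to $e^{3\bar b_i}\cQ_0\,d\st$, locally uniformly in $(\st,\sx)$. By \eqref{shift}, the ray lies in $\{|\sx-\st|\le C_Ra^2\}$, and the endpoint $t_n$ lies in $\{|\st|\le C_Ra^2\}$. Put
\[
\eta(h):=\int_\R\sup_{|\sx-\st|\le h}|\cQ_0(\st,\sx)-\cQ_0(\st,\st)|\,d\st+\int_{-h}^h\sup_\sx|\cQ_0|\,d\st .
\]
By dominated convergence, $\eta(h)\to0$ as $h\to0$. Because $\cQ_0$ is odd in $\sx$, the integral of $-\cQ_0(\st,\st)$ equals $I_-$ over $(-\infty,0)$ and $I_--I_+$ over $\R$. Both numbers are at least $2\kappa$. Letting $w\to0$ and then $\Lambda\to\infty$ in \eqref{db}, we get
\[
\liminf_{w\to0}\,(b_n-\bar b_n)\ge a^2\bar\Sigma_n\big(2\kappa-\eta(C_Ra^2)\big)-C_Ra^{5/2}.
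\]
Since $\bar\Sigma_n\ge1/C_R$, statement (i) follows for small $a_R$.

(ii) By \eqref{D1}, $N\le(1+o(1))\bar N$. Expand $|\bar u+v|_0^2$ in the definition of $\cZ$. The cross term is at most $\bC\int Y(v)^{1/2}=o(1)$. Hence
\[
\cZ(u;T')\le\cZ(\bar u;T')+2a^2\int_0^{T'}\!\!\int_0^1\bar N|p|_0^2s^{1/2}\hs+2\int_0^TZ(v-ap)+o(1).
\]
By Lemma \ref{lem:conc}, the double integral is at most $C\bar\Sigma_n\iint\mathsf e+o(1)$, with $C$ absolute. The next term is at most $C_Ra^3\le a^2$.

(iii) On a strip $\{s\le s_0\}$ we have $|\bar B|,\,1-\bar A\le\frac14$. There $|\delta B|+|\delta A|\le C_Ra<\frac14$. On $\{s\ge s_0\}$, both $\delta B$ and $\delta A$ tend to zero uniformly, by \eqref{P1} and \eqref{D1}.
\end{proof}

\begin{proposition}[\bf Unbounded blue-shift from small perturbations]\label{prop:iter}
Let $u^\flat$ be as in Theorem \ref{thm:main}, let $\mu>0$, and let $M$ be an integer, large in terms of $c_0$. There are times $0<t_*<T\le(M+1)\pi/c_0$, an index $n$, a number $R$, and smooth solutions $u^j$ on $[0,T]$ with rays $\gamma^j$, $j\in\mathbb N$, such that:
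\begin{itemize}
\item[(i)] $\|u^j(0)-u^\flat(0)\|_2^2\le C(c_0)/M$ and $\sup_{[0,T]}\|u^j-u^\flat\|_1\le\mu/2$;
\item[(ii)] every $u^j$ is $R$-bounded on $[0,t_*]$;
\item[(iii)] $n\pi-\gamma^j(t_*)\in(\frac\pi8,\frac{3\pi}8)$, the $n$-th passage occurs before $T$, and $b_n^j\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
{\sc Step 1: choice of the ray.} For $u^\flat$, regard $t_n$ and $b_n$ as functions of $\gamma_0\in[0,\pi]$. Differentiating $\gamma(t_n)=n\pi$ gives $e^{-b_n}=-c(t_n,0)\,dt_n/d\gamma_0\le-dt_n/d\gamma_0$. By periodicity, $t_n(\pi)=t_{n-1}(0)$. Hence
\[
\int_0^\pi\sum_{n\le M}e^{-b_n}\,d\gamma_0\le t_M(0)\le M\pi/c_0 .
\]
So some $\gamma_0\in(0,\frac\pi2)$ has $\sum_{n\le M}e^{-b_n}\le2M/c_0$. By Jensen's inequality, the corresponding ray $\gamma^\flat$ has $\Sigma^\flat_M\ge(c_0/2)^3M\ge1$. Define $T_n$ by $\gamma^\flat(T_n)=n\pi-\frac\pi4$, and put $T:=T_{M+1}$. Fix $R_0\ge2$ larger than $T$, than $\|u^\flat(0)\|_2+1$, and than the maxima of $|B^\flat|$ and $1/A^\flat$ on $[0,T]$.

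\smallskip\noindent{\sc Step 2: the iteration.} Start from $u^0:=u^\flat$. All rays begin at $\gamma_0$. We maintain on $[0,T]$ the conditions
\begin{equation}\label{ind}
|B^j|<R_0,\quad A^j>1/R_0,\quad|\gamma^j-\gamma^\flat|<\tfrac\pi8,\quad\|u^j-u^\flat\|_1<\tfrac\mu2,\quad\|u^j(0)-u^\flat(0)\|_2\le1 .
\end{equation}
They imply that exactly $n-1$ passages precede $T_n$. By Lemma \ref{lem:control}, $u^j$ is $R_j$-bounded, where $R_j$ is a nondecreasing function of $\max\{R_0,\cZ(u^j;T)\}$. We obtain $u^{j+1}$ from Proposition \ref{prop:step}, with
\[
a_j:=\min\{a_{R_j},(\Sigma_M^j)^{-1/2}\}
\]
and $w$ so small that the first four conditions in \eqref{ind} persist. As $p_w(0)$ tends weakly to zero in $\cH^2$, we can also arrange that
\begin{equation}\label{orth}
\|u^{j+1}(0)-u^\flat(0)\|_2^2\le\|u^j(0)-u^\flat(0)\|_2^2+2a_j^2 .
\end{equation}
Proposition \ref{prop:step}(i) gives the Riccati inequality
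\[
\Sigma_M^{j+1}-\Sigma_M^j\ge3\kappa a_j^2\sum_{n\le M}e^{3b_n^j}\Sigma_n^j\ge\tfrac32\kappa a_j^2(\Sigma_M^j)^2 .
\]
Since $a_j^2\Sigma_M^j\le1$, it follows that $1/\Sigma_M^j-1/\Sigma_M^{j+1}\ge\frac{3\kappa}{2+3\kappa}a_j^2$. Summing,
\begin{equation}\label{suma}
\sum_{i\le j}a_i^2\le C/\Sigma_M^\flat\le C(c_0)/M .
\end{equation}
Together with \eqref{orth}, this proves (i). For large $M$ it also restores the last condition in \eqref{ind}, so the iteration never stops.

\smallskip\noindent{\sc Step 3: divergence.} Each sequence $(b_n^j)_j$ is increasing. Suppose that all $M$ of them are bounded. Then $\Sigma_M^j$ is bounded, and so is $\cZ(u^j;T)$, by Proposition \ref{prop:step}(ii) and \eqref{suma}. Hence $\inf_ja_j>0$, which contradicts \eqref{suma}.

Let $n$ be the first index with $b_n^j\to\infty$, and put $t_*:=T_n$. Then (iii) holds. Since $\Sigma_{n-1}^j$ is bounded, the same argument bounds $\cZ(u^j;t_*)$. Lemma \ref{lem:control} now gives (ii).
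\end{proof}

\section{Formation of a trapped surface}\label{sec:trapped}

It remains to convert a large blue-shift into collapse.

\begin{proposition}[\bf Collapse of a blue-shifted pulse]\label{prop:trap}
Let $\bar u$ be a smooth solution on $[0,T]$, and let $\gamma$ be a ray. Suppose that $0<t_*<t_n<T$ and $x_*:=n\pi-\gamma(t_*)\in(\frac\pi8,\frac{3\pi}8)$. Put $\Lambda:=2e^{b_n-b(t_*)}$. For all small $w$ there is a smooth $v_w$ with
\begin{equation}\label{last}
\|v_w\|_k\le C\Lambda^{-3/2}(\Lambda w)^{2-k}\qquad(k=0,1,2,3),
\end{equation}
where $C$ is absolute, such that the future Cauchy development of the data $\bar u(t_*)+v_w$ contains a closed trapped surface.
\end{proposition}

\begin{proof}
{\sc Step 1: null coordinates.} Write $g=-\Omega^2d\su\,d\sv+r^2h_B$, so that $r=\tan x$ wherever \eqref{metric} applies. Put
\[
r_+:=r_\sv,\quad r_-:=-r_\su,\quad\chi:=\frac{\Omega^2}{4r_-},\quad\theta:=r^{3/2}B_\sv,\quad\xi:=r^{3/2}B_\su,\quad\mathsf A:=g(\nabla r,\nabla r)=1+r^2-\frac m{r^2}.
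\]
Then $r_+=\chi\mathsf A$, and the Einstein equations give (compare \cite{DH2,Do})
\begin{equation}\label{null}
\begin{gathered}
\partial_\sv m=\frac{2\theta^2}\chi+2rr_+W,\qquad\partial_\sv\log r_-=2\chi\Big(r+\frac m{r^3}-\frac Wr\Big),\qquad\partial_\su\log\chi=-\frac{2\xi^2}{r^2r_-},\\
\partial_\sv\xi=\frac{3r_-\theta}{2r}-\frac{\chi r_-W_B}{2\sqrt r},\qquad\partial_\su\theta=-\frac{3r_+\xi}{2r}-\frac{\chi r_-W_B}{2\sqrt r}.
\end{gathered}
\end{equation}
Away from $r=0$, the functions $r,\log\Omega,B$ solve a semilinear wave system in $1+1$ dimensions, whose right side involves no derivatives of $\Omega$, and the constraints propagate. A smooth solution therefore continues as long as $\log r$, $\log\Omega$, $B$, $r_\pm$, $\theta$ and $\xi$ are bounded.

On the background, take $\sv:=\frac12e^{-b_n}(\gamma_0-U(t,n\pi-x))$. The ingoing part of the ray is $\{\sv=0\}$. Normalize $\su$ by $\su=-r$ on it, and write $\rho:=-\su$. On $\{\sv=0\}$ we have $r_-=1$ and $\chi=e^{b_n-b(t)}/A$. Smoothness at the centre gives there
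\begin{equation}\label{bg}
\chi=1+O(\rho),\qquad B=O(\rho^2),\qquad\theta,\xi=O(\rho^{5/2}),\qquad m=O(\rho^6).
\end{equation}

\noindent{\sc Step 2: the data.} Fix $f\in C_c^\infty(0,1)$ with $\int\dot f^2=1$, and a large absolute constant $K$. Put $r_*:=\tan x_*$ and $E:=Kw^{1/2}$. Define $v_w$ on $\{t=t_*\}$ by
\[
\delta B:=Ew\,r_*^{-3/2}f(\sv/w),\qquad\delta P:=\partial_x\delta B .
\]
Since $\sv_x(t_*,x_*)=1/\Lambda$, \eqref{last} holds. The induced metric and second fundamental form are unchanged for $x\le x_*$.

For the perturbed solution we keep the background values of $\su$ and $\sv$ on the slice. There $\partial_\sv=(\partial_x+c^{-1}\partial_t)/(2\sv_x)$ and $\partial_\su=(\partial_x-c^{-1}\partial_t)/(2\su_x)$. So $r$, $r_\pm$ and $\xi$ are unchanged on the slice, $B$, $m$ and $\chi$ change by $O(w)$, and $\theta$ changes by $E\dot f(\sv/w)+O(w)$.

We solve in the part of the strip $\{0\le\sv\le w,\ \rho\ge Kw\}$ lying to the future of the slice. For any quantity $h$, let $[h]$ be its value at $(\su,\sv)$ minus the background value at $(\su,0)$. Put $\Theta:=[\theta]-E\dot f(\sv/w)$. On the initial segment, $\Theta$ and all brackets other than $[\theta]$ are $O(w)$.

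\smallskip\noindent{\sc Step 3: estimates in the strip.} In this step $h\lesssim h'$ means $|h|\le(C+\bC\sqrt\rho\,)h'$, with $C$ independent of $K$ and of the background. Put $\delta:=w/\rho$. Then $K\delta\le1$ and $wE^2\le\rho^2$. A quantity that is $\lesssim\delta^{1/2}$ is small when $K$ is large and $w$ is then taken small. Assume as a bootstrap that
\[
|\Theta|\le E,\qquad|[\log r]|,\ |[\log r_-]|,\ |[\log\chi]|,\ |[B]|\le1 .
\]
By \eqref{bg}, $\theta\lesssim E+\rho^{3/2}$. Integrating in $\sv$,
\[
[B]\lesssim\delta(E\rho^{-1/2}+\rho)\lesssim\delta^{1/2}.
\]
The first equation in \eqref{null} gives $\partial_\sv m\lesssim E^2+\rho+|m|/\rho$. Hence $m\lesssim\rho^2$ and $\mathsf A,r_+\lesssim1$. Integrating the equations in $\sv$ again, we find
\begin{equation}\label{vint}
[m]-\int\frac{2\theta^2}\chi\,d\sv\lesssim w\rho,\qquad[\log r],\ [\log r_-]\lesssim\delta,\qquad[\xi]\lesssim\delta(E+\rho^{3/2}).
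\end{equation}
The equation for $\chi$ now gives
\[
\partial_\su[\log\chi]\lesssim\rho^{-2}\big([\xi]^2+\rho^{3/2}|[\xi]|+\rho^3\delta\big)\lesssim w/\rho^2,
\]
so $[\log\chi]\lesssim\delta$. Since $[m]\lesssim Kw\rho$, it follows that $[r_+]\lesssim K\delta$. The last equation in \eqref{null} gives
\[
\partial_\su\Theta\lesssim\rho^{-1}|[\xi]|+K\delta\rho^{1/2}+\rho^{-1/2}|[B]|\lesssim Ew\rho^{-2}+Kw\rho^{-1/2}.
\]
Therefore $|\Theta|\le(C/K+o(1))E$. All bootstrap assumptions are improved, so the solution exists in the whole strip.

\smallskip\noindent{\sc Step 4: conclusion.} On the segment $\rho=Kw$, the quantities $r/\rho$, $\chi$ and $\theta/E$ equal $1$, $1$ and $\dot f$, up to errors of size $C/K+o(1)$. By \eqref{vint}, at $\sv=w$ we have $m/(Kw)^2=2$ and $\mathsf A=-1$, up to errors of the same size. For large $K$ and small $w$, this gives $r_\su<0$ and $r_\sv=\chi\mathsf A<0$. The corresponding three-sphere is trapped.

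Near $\sv=0$ the solution coincides with the background, because $f$ vanishes near $0$. The strip and the background region $\{t\ge t_*,\ \sv\le0\}$ thus form a smooth Cauchy development of the ball $\{t=t_*,\ \sv\le w\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Choose $M\le C(c_0)\e^{-2}$ so large that Proposition \ref{prop:iter} gives $\|u^j(0)-u^\flat(0)\|_2\le\e/2$. By statement (ii) there, $|b^j(t_*)|\le C_R$. Hence $\Lambda_j:=2e^{b_n^j-b^j(t_*)}\to\infty$. Fix $j$ so large that $a:=C\Lambda_j^{-3/2}$, with $C$ from \eqref{last}, satisfies $a\le a_R$ and $C_Ra\le\e/2$.

Let $v_w$ be given by Proposition \ref{prop:trap} for $\bar u=u^j$. Let $p$ solve $\partial_tp=\cA[\bar c,0]p$ with $p(t_*)=v_w/a$. By \eqref{last}, it satisfies \eqref{peq} with $t_0=t_*$ and width $\Lambda_jw$. We apply Proposition \ref{prop:pert} backwards in time, on $[0,t_*]$. For small $w$ it gives a smooth solution $u$ with
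\[
u(t_*)=u^j(t_*)+v_w,\qquad\|u(0)-u^j(0)\|_2\le\e/2,\qquad\sup_{[0,t_*]}\|u-u^j\|_1\le\mu/2 .
\]
This solution has all the required properties, with $t_*$ as the time $T$ of the theorem.\qed

\appendix

\section{Tame estimates}\label{app:tame}

We prove Lemma \ref{lem:tame}. Put $W_0:=W/B^2$ and
\[
J:=N\hs(\fe+\hs W_0\phi^2),\qquad\tilde J:=N\hs\big(W\fe+(W_B/B)\phi q-\hs W_0\phi^2\big).
\]
With the average $\hat J$ of Section \ref{sec:setting}, we have $G=\vp\hat J$, $\hat J'=(J-3\hat J)/s$, and
\begin{equation}\label{hprime}
G'=\hs(J-2\hat J)-s\hat J,\qquad(NW/s)'=\hs^2\tilde J .
\end{equation}
Let $h$ stand for $G$ or $NW/s$. The terms of \eqref{Nk} with $i=0$ are $\lesssim Z\|u\|_k$, by \eqref{P3}.

\smallskip\noindent{\bf The case $k\le3$.} We have $|J|+|\tilde J|\lesssim\hs|u|_0^2$ and $|\hat J|\lesssim s^{-3/2}Z$. When $k=3$ we may use $\vp|u|_0\lesssim1$. It gives $|N'|+|B'|\lesssim\hs|u|_0$, $|N''|+|B''|\lesssim|u|_1+|u|_0/\vp$, and $|J'|+|\tilde J'|\lesssim\hs|u|_0(|u|_1+|u|_0/\vp)$. So \eqref{hprime} yields
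\[
|h'|\lesssim\hs^2|u|_0^2+s^{-3/2}Z,\qquad|h''|\lesssim\hs^2|u|_0\big(|u|_1+|u|_0/\vp\big)+s^{-5/2}Z ,
\]
the second bound being needed only for $k=3$. The terms containing $Z$ contribute $\lesssim Z\|u\|_k$, by \eqref{hardy}. The remaining cubic terms are
\begin{equation}\label{cubic}
\big\|\hs^2|u|_0^3\big\|_{(1)}\qquad\text{and}\qquad\big\|\hs^2|u|_0^2(|u|_1+|u|_0/\vp)\big\|_{(2)}.
\end{equation}
Split $(0,1)$ into dyadic intervals $D$ on which $\vp\simeq|D|$. For $j=1,2$, the Gagliardo--Nirenberg inequalities on $D$ give
\[
\Big\||u|_0^2\sum_{l<j}\vp^{l+1-j}|u|_l\Big\|_{L^2(D)}\lesssim\big\||u|_0\big\|_{L^2(D)}^2\Big\|\sum_{l\le j}\vp^{l-j}|u|_l\Big\|_{L^2(D)} .
\]
On $D$ we have $\hs^2\||u|_0\|^2_{L^2(D)}\lesssim\hs s^{-1/2}Z$. Summing over $D$ and using \eqref{hardy}, we bound \eqref{cubic} by
\[
Z\sum_{l\le j}\big\|\hs s^{-1/2}\vp^{l-j}|u|_l\big\|_{(j)}\lesssim Z\|u\|_{j+1}.
\]

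Consider now the last term of \eqref{Nk}. If a derivative falls on $NW_2(B)$, the result is bounded by \eqref{cubic}. For $j=1$ this uses only $|B'|\lesssim|u|_0$ and $\hs^2\phi^2|N'|\lesssim|B|\hs^3|u|_0^3$. Otherwise, we apply on each $D$ the inequality
\[
\|(f^2)^{(j)}\|_{L^2(D)}\lesssim\|f\|_{L^\infty(D)}\sum_{l\le j}|D|^{l-j}\|f^{(l)}\|_{L^2(D)}
\]
to $f=\hs\phi$. By \eqref{P2} and \eqref{hardy}, the total is $\lesssim Z^{1/2}\sum_{l\le j}\|s^{-3/4}\hs\vp^{l-j}\phi^{(l)}\|_{(j)}\lesssim Z^{1/2}\sM_{j+1}(u)$. In all these uses of \eqref{hardy}, the powers of $s$ and $\hs$ are at least $-\frac12$.

\smallskip\noindent{\bf The case $k\ge4$.} Constants may now depend on $\|u\|_3$. Put $\Lambda:=(1+\|u\|_k)^{1/(k-3)}$. By interpolation, $\|u\|_{l+2}\lesssim\Lambda^{l-1}$ for $1\le l\le k-2$. For $\alpha\ge0$, write $f\in\cC_\alpha$ if
\[
\|\vp^\alpha f\|_\infty\lesssim1,\qquad\|\vp^{\alpha+l/2}f^{(l)}\|_{L^2(ds)}\lesssim\Lambda^{l-1}\quad(1\le l\le k-2).
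\]
For $\sigma>0$, Cauchy--Schwarz gives $\|\vp^\sigma f\|_\infty\lesssim\|\vp^{\sigma+1/2}(|f|+|f'|)\|_{L^2}$. Hence $f\in\cC_\alpha$ also satisfies $\|\vp^{\alpha+l/2}f^{(l)}\|_\infty\lesssim\Lambda^l$ for $l\le k-3$. Placing the factor with more derivatives in $L^2$, we get
\begin{equation}\label{prod}
\big\|\vp^{\alpha+\tilde\alpha+(l+\tilde l)/2}f^{(l)}\tilde f^{(\tilde l)}\big\|_{L^2}\lesssim\Lambda^{(l+\tilde l-1)_+},\qquad f\in\cC_\alpha,\ \tilde f\in\cC_{\tilde\alpha},\ l+\tilde l\le k-2 .
\end{equation}
Thus $\cC_\alpha\cC_{\tilde\alpha}\subset\cC_{\alpha+\tilde\alpha}$, and smooth functions of elements of $\cC_0$ lie in $\cC_0$. A bounded $f$ with $f'\in\cC_{1/2}$ lies in $\cC_0$. By \eqref{hardy}, $\vp\,\cC_\alpha\subset\cC_{\alpha-1}$ for $\alpha\ge1$. The average $J\mapsto\hat J$ preserves $\cC_1$, by Minkowski's inequality and $\vp(s)\le\vp(\tau s)/\tau$.

Hardy's inequality shows that $\phi\in\cC_{1/2}$, $\psi\in\cC_1$ and $\phi'\in\cC_{3/2}$. Hence $\vp\phi',q\in\cC_{1/2}$, $B\in\cC_0$ and $Z\lesssim1$. Next, $(\log N)'=\hs^2(4\vp q^2+(\vp\psi)^2)\in\cC_{1/2}$, so $N\in\cC_0$. It follows that $J,\tilde J\in\cC_1$, and $h'\in\cC_1$ by \eqref{hprime}. Since $\vr_j^{1/2}\le\vp^{3/2+(j-1)/2}$, \eqref{prod} bounds all terms of \eqref{Nk} with $i\ge1$ by $C\Lambda^{k-3}$.

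Finally, $f:=NW_2(B)\phi^2$ satisfies $f\in\cC_1$ and $f'\in\cC_2$. Since $\hs^2\vr_j^{1/2}\le\vp^{2+(j-1)/2}$, we get $\|(\hs^2f)^{(j)}\|_{(j)}\lesssim\Lambda^{k-3}$ for $j<k$. As $\Lambda^{k-3}=1+\|u\|_k$, the lemma follows.\qed

\section{Cauchy stability of anti-de Sitter space}\label{app:cauchy}

We prove Theorem \ref{thm:intro}(i). By \eqref{coeff} and \eqref{P1}, there is $\eta_0>0$ such that $\|u\|_2\le\eta_0$ implies $c\ge\frac12$, $|B|\le1$ and $|\cV|\lesssim1/s$. Let $\|u(t_0)\|_2=\eta\ll\eta_0$. Consider an initial subinterval of $[t_0,t_0+1]$ on which $\|u\|_2\le\eta_0$ and $\int Z\le1$. Proposition \ref{prop:ap}(ii) gives $\|u\|_{S^2}\lesssim\eta$ there. By \eqref{sys} and \eqref{hardy},
\[
\frac d{dt}\int s^{-3/2}\vr_0\,\phi\psi=\int s^{-3/2}\vr_0\,c\psi^2+O(\sM_2(u)^2),\qquad Z\lesssim\int s^{-3/2}\vr_0\psi^2+\sM_2(u)^2 .
\]
Also $|\int s^{-3/2}\vr_0\phi\psi|\le Y\lesssim\eta^2$. Hence $\int Z\,dt\lesssim\eta^2$. By continuity and Proposition \ref{prop:ap}(iii), the solution exists and satisfies these bounds on all of $[t_0,t_0+1]$.

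By \eqref{energy} and Lemma \ref{lem:tame}, $\mathcal E_2(u)\simeq\|u\|_2^2$ changes by $O(\eta^3)$ on this interval. Starting from $\mathcal E_2\lesssim\e^2$, we can therefore repeat the argument on $(C\e)^{-1}$ consecutive unit intervals while $\mathcal E_2$ stays $\lesssim\e^2$.\qed

\end{document}
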